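# Automorphisms and isomorphisms of classical groups without isotropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be an adjoint classical group, possibly anisotropic, over an infinite field of odd or zero characteristic. Every abstract isomorphism from its group of rational points to that of an adjoint absolutely simple group is standard. The same holds for congruence subgroups over semilocal domains. Both statements follow from a criterion for an abstract homomorphism to be standard.

## 0. Introduction

Suppose that $k$ is an infinite field with $\operatorname{char}k\ne2$ and $(A,*)$ is a central simple $k$-algebra with involution in the sense of [KMRT98]; the algebra $D\times D^{\rm op}$ with the exchange involution is allowed. Let $U$ be the identity component of the group $\{x\;;\;x^*x=1\}$ and let $G$ be its adjoint group. We call $G$ *classical* if it is absolutely simple. This covers all adjoint groups of types $A,B,C,D$ except the triality forms of $D_4$ [KMRT98, §26].

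Klyachko [Kly07] proved that the isomorphisms of adjoint Chevalley groups of rank at least 2 over $\mathbb Q$-algebras and similar rings come from isomorphisms of the corresponding Lie rings. More general rings and non-split groups are treated in [Bun23], [Gvo25] and [BMa26]. These papers, like the theorem of Borel and Tits [BTi73] over fields, depend on unipotent elements.

An anisotropic group may have no unipotent elements, no involutions, and no proper connected subgroups other than maximal tori. Its isomorphisms are the subject of an old problem (see [JWW81], [Wei82] and the introduction to [Gvo25]). The published solutions known to me restrict the field or the group. They concern global fields [Mar91], local fields [Pin98], real closed fields [Wei79], groups split by a quadratic extension [Wei81], and forms of sufficiently large dimension (see [HO'M89], [Jam88]). Below, $A$ may be any division algebra with involution, over any infinite field of characteristic $\ne2$.

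We call an infinite commutative domain $R$ *suitable* if it is a field or has non-zero Jacobson radical. Every infinite semilocal domain is suitable. A *level* is a non-zero ideal $J$ contained in the radical, or $J=R$ if $R$ is a field. The levels form a base of neighbourhoods of zero in the fraction field $k$, and rational maps are continuous in this topology wherever they are defined. For a $k$-group $X\subseteq{\rm GL}_N$, put $X_J=X(k)\cap(1+M_N(J))$.

A subgroup of $G(k)$ is *big* if it contains the image of some $\widetilde G_J$, where $\widetilde G$ is the simply connected cover. For classical $G$, a subgroup is *full* if it contains the image of some $U_J$. The group $G(k)$ is full, and so is $G(R)$ for any model of $G$ over $R$.

**Isomorphism theorem.** *Let $R\ni\frac12$ and $R'$ be suitable rings with fraction fields $k$ and $k'$. Let $G$ be a classical $k$-group and $G'$ any adjoint absolutely simple $k'$-group. Then every isomorphism from a full subgroup of $G(k)$ onto a big subgroup of $G'(k')$ has the form $\gamma\mapsto\theta(\sigma\gamma)$ for a unique field isomorphism $\sigma\colon k\to k'$ and a unique $k'$-isomorphism $\theta\colon{}^\sigma G\to G'$.*

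An element of a simple algebraic group is *strongly regular* if its centraliser is a maximal torus.

**Homomorphism theorem.** *Let $R$, $k$ and $G$ be as above and let $\Gamma\subseteq G(k)$ be full. Let $G'$ be an adjoint simple group over an algebraically closed field $K$. For a homomorphism $\varphi\colon\Gamma\to G'(K)$ with Zariski dense image, the following are equivalent:*

(a) *$\varphi(\gamma)$ is strongly regular for all $\gamma\in\Gamma$ in some non-empty Zariski open subset of $G$;*

(b) *$\varphi(\gamma)=\theta(\sigma\gamma)$ for a field embedding $\sigma\colon k\to K$ and an isomorphism $\theta\colon{}^\sigma G\to G'$.*

Condition (a) cannot be omitted, as the reduction ${\rm SO}_3(\mathbb R((t)))={\rm SO}_3(\mathbb R[[t]])\to{\rm SO}_3(\mathbb R)$ shows.

The plan of passing to curves and differentiating comes from [Kly07]. In place of unipotent elements we use an identity from the theory of discrete integrable systems: the consistency of the non-commutative Hirota equation, due to Bobenko and Suris [BSu02]. It shows that the values of $\varphi$ on an infinite family of curves depend algebraically on finitely many of them. The use of trace rings in Section 7 is in the spirit of [Pin98].

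The theorems do not cover characteristic 2 or an exceptional $G$. Nor do they cover an isomorphism between two big subgroups neither of which is full, which is the general situation for two spinor or special unitary groups.

## 1. Generic elements

In Sections 1–7, $\varphi$ has dense image and satisfies (a), and $R$ is uncountable. We use an $R$-order of $A$ to define $U_J$, and fix a level $J$ such that $\Gamma$ contains the image of $U_J$. We also write $\varphi$ for the resulting homomorphism of $U_J$.

**Lemma 1.** *The map $\varphi$ is injective on $\Gamma$. The image of each $U_{J'}$ with $J'\subseteq J$, and of each non-central normal subgroup of $U_J$, is dense in $G'$.*

*Proof.* A non-trivial kernel would be dense in $G$, contrary to (a). Among the closures of the groups $\varphi(U_{J'})$ there is a smallest one. It is non-trivial and normalised by $\varphi(\Gamma)$, so it is $G'$. The last claim follows from the simplicity of $G'$. ∎

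Let $\mathfrak u={\rm Lie}\,U$ and ${\rm cay}(X)=(1+X)(1-X)^{-1}$. The map ${\rm cay}\colon\mathfrak u\to U$ is birational and commutes with conjugation. We call $X$ the *Cayley coordinate* of ${\rm cay}(X)$.

Fix $a\in J$ transcendental over the prime field. Fix a countable subfield $k_0\ni a$ over which $(A,*)$ and the open set in (a) are defined. For a countable field $L\supseteq k_0$, a tuple of points of $U(k)$ is *$L$-generic* if it lies in no proper closed $L$-subvariety. The word *generic* alone means $k_0$-generic.

The Cayley map shows that $U_J$ contains $L$-generic tuples for every such $L$. Dominant rational maps over $L$ are defined at $L$-generic points and preserve $L$-genericity.

A generic pair $(w,w')$ lies in no proper connected closed subgroup of $U$. Indeed, $w$ generates a dense subgroup of a maximal torus. Only finitely many connected closed subgroups contain this torus, and all are defined over $\overline{k_0(w)}$. So $w'$ avoids the proper ones.

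## 2. Rhombi

For $b\in J$ with $b^2\ne1$, put
$$f_b(x)=(x+b)(bx+1)^{-1}.$$
In the Cayley coordinate, this is multiplication by $\lambda_b=(1-b)/(1+b)$. So $f_b$ is a birational transformation of $U$ and commutes with conjugation and inversion. Moreover, $f_bf_{b'}=f_{(b+b')/(1+bb')}$. Wherever it is defined, $f_b$ preserves $U_J$. Most importantly, $f_b(x)$ commutes with $x$.

Suppose that a rational function $r(p)$ is built from the maps $f_b$ by products and inverses. The map $r\colon U\to U$ acts coordinatewise on a diagonal maximal torus. Hence
$$\text{if } r \text{ is non-constant as a scalar function, then } r\colon U\to U \text{ is dominant.}\tag{1}$$

The next identity is [BSu02, Theorem 1] with different parameters.

**Lemma 2.** *Let $b,b'\in J$ with $b^2,b'^2,(bb')^2\neq1$. Put $q=f_{-bb'}(p)$, $w=f_b(x)q^{-1}$ and $w'=q\,f_{b'}(p^{-1}x)$. Then*
$$f_{b'}(w)\,p=f_b(w'),\tag{2}$$
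*and the map $(x,p)\mapsto(w,w')$ is birational.*

*Proof.* Both sides of (2) have the form $(Px+Q)(P'x+Q')^{-1}$ with coefficients commuting with $p$. Such maps compose as $2\times2$ matrices. Using $p=(q+bb')(1+bb'q)^{-1}$, we find that both sides have the matrix
$$\begin{pmatrix}1+bb'q& b+b'q\\ (b'+bq)p^{-1}&1+bb'q\end{pmatrix}.$$
Identity (2) recovers $p$ from $(w,w')$, and then $q$ and $x$ are recovered as well. ∎

We also need translations. Put $m_p(x)=f_a(xp)f_{-a}(p)^{-1}$. This fractional linear map fixes $-1$, so it is affine in the Cayley coordinate. Its constant term is $\beta(p)={\rm cay}^{-1}(f_a(p)f_{-a}(p)^{-1})$, and the map $\beta\colon U\to\mathfrak u$ is dominant by (1). Therefore
$$m_pf_bm_p^{-1}\colon\ X\mapsto\lambda_bX+(1-\lambda_b)\beta(p).\tag{3}$$

## 3. Nondegeneracy

**Proposition 1.** *If $(w,w')$ is a generic pair in $U_J$, then the centralisers of $\varphi(w)$ and $\varphi(w')$ generate $G'$.*

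*Proof.* Let $N$ be the connected group generated by these two maximal tori, and put $S=\{x\in U_J\;;\;\varphi(x)\in N\}$. If $x\in S$ is generic, then $\varphi(x)$ lies in a maximal torus of $N$, and this torus is its centraliser in $G'$. Hence $f_b(x)\in S$ whenever it is defined.

The irreducible curves $b\mapsto f_b(w)$ and $b\mapsto f_b(w')$ are closed under inversion and pass through $1$, and through $w$ and $w'$ respectively. By Section 1 they generate $U$, so some product of them is dominant. Substituting algebraically independent values $b\in J$, we see that $S$ contains $L$-generic elements for every countable $L$.

Choose a generic tuple $({\rm cay}(X_0),p_1,\dots,p_n)$ in $S$, where $n=\dim U$. Let $L$ be the field it generates over $k_0$. The vectors $\beta(p_i)$ form a basis of $\mathfrak u$.

Let $s_1,\dots,s_n\in J$ be algebraically independent over $L$, and put $b_i=s_i/(2-s_i)$. By (3), the map $m_{p_i}f_{b_i}m_{p_i}^{-1}f_{b_i}^{-1}$ is the translation by $s_i\beta(p_i)$. Apply these maps successively to ${\rm cay}(X_0)$. Every element to which some $f_b$ is applied is generic, because $X_0$ is generic over $k_0(p_i,s_i)$. Hence
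$${\rm cay}\Big(X_0+\sum s_i\beta(p_i)\Big)\in S.$$

Thus $S$ contains all $L$-generic points of a neighbourhood of ${\rm cay}(X_0)$. Every $g\in U(k)$ close to $1$ is a quotient of two such points. So $S$ contains some $U_{J'}$, and $N=G'$ by Lemma 1. ∎

Let $\Omega$ be a set. A subgroup $S$ of the group of all maps $\Omega\to U_J$ is called *closed* if it has the following property.

**(CL)** *Suppose that $w,w',p\in S$ and that $(w,w')$ is a generic pair at each point of $\Omega$. If a map $z$ commutes with $w$, and $zp$ commutes with $w'$, then $z\in S$.*

Every set of maps has a closure. Each element of the closure already lies in the closure of a finite subset.

An algebra $\mathcal O$ of functions $\Omega\to K$ defines a Zariski topology on $\Omega$. A function is *regular* if it is locally a quotient of two elements of $\mathcal O$.

**Proposition 2.** *The maps $z\colon\Omega\to U_J$ for which $\varphi\circ z$ is regular form a closed subgroup.*

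*Proof.* Choose an irreducible projective representation $G'\to{\rm PGL}(E)$ that is a closed embedding, for instance the one whose highest weight is the sum of the fundamental weights.

For strongly regular $g\in G'$, let $\mathcal T(g)\subseteq{\rm End}\,E$ be the linear span of the centraliser of $g$. This is a morphism to a Grassmannian. Indeed, it becomes one on the étale cover $G'/T'\times T'_{\rm sr}$ of the strongly regular locus, where $T'$ is a maximal torus.

In the situation of (CL), $\varphi(z)$ is represented by a solution $g$ of the linear system
$$g\in\mathcal T(\varphi w),\qquad g\,\varphi(p)\in\mathcal T(\varphi w').$$
For any other solution $g_1$, the operator $g_1g^{-1}$ lies in $\mathcal T(\varphi w)\cap\mathcal T(\varphi w')$. It commutes with $G'$ by Proposition 1, so it is a scalar. Thus the solution space is a line at every point of $\Omega$, and this line is regular by Cramer's rule. ∎

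## 4. Turns

A *mark* is a pair $(u,\varepsilon)$ with $u\in U_J$ and $\varepsilon=\pm1$. For $y\in U_J$, put
$$y\langle u,\varepsilon\rangle=f_{\varepsilon a}(yu^{-1}).$$
We move the point $y$ and the marks simultaneously, by steps of two kinds:

* **(S1)** $y\mapsto lyr$ and $(u,\varepsilon)\mapsto(lur,\varepsilon)$, where $l,r\in U_J$;
* **(S2)** $y\mapsto f_b(y)$ and $(u,\varepsilon)\mapsto(f_{-\varepsilon ab}(u),\varepsilon)$, where $b\in J\cap k_0$.

Step (S1) conjugates $y\langle u,\varepsilon\rangle$ by $l$. Step (S2) is controlled by the following lemma, in which all elements are maps on $\Omega$.

**Lemma 3.** *Let $(y,u)$ be pointwise generic and put $q=f_{-\varepsilon ab}(u)$. If a closed subgroup contains $y$, $u$, $q$, $f_b(y)$ and $y\langle u,\varepsilon\rangle$, then it contains $f_b(y)\langle q,\varepsilon\rangle$.*

*Proof.* Apply Lemma 2 with $x=y$, $p=u$ and $b'=\varepsilon a$. The elements $w=f_b(y)q^{-1}$ and $w'=qu^{-1}\,y\langle u,\varepsilon\rangle\,u$ lie in the subgroup and form a generic pair. The required element $z=f_{b'}(w)$ commutes with $w$, and $zu=f_b(w')$ commutes with $w'$. ∎

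Consider three steps (S2) with $b=a$, $-2a/(1+a^2)$, $a$. They move the point around the triangle
$$y\to f_a(y)\to f_{-a}(y)\to y.$$
The marks do not return to their places. The first component of $(u,\varepsilon)$ undergoes
$$f_{-\varepsilon a^2}\,f_{2\varepsilon a^2/(1+a^2)}\,f_{-\varepsilon a^2}=f_{\varepsilon d},\qquad d=\frac{2a^4}{a^4-2a^2-1}.$$

A *turn with centre $v$* consists of right multiplication by $v^{-1}$, this triangle traversed in either direction, and right multiplication by $v$. It fixes the point and acts on the marks by $\delta_v^{\pm1}$, where
$$\delta_v(u,\varepsilon)=(f_{\varepsilon d}(uv^{-1})v,\varepsilon).$$
Let $\Delta$ be the group of birational transformations of $U\times\{\pm1\}$ generated by the $\delta_v$ with generic $v\in U_J$. Let $\Gamma_1$ consist of those $\gamma\in U_J$ for which conjugation of the marks by $\gamma$ belongs to $\Delta$.

**Lemma 4.** *$\Gamma_1$ is a non-central normal subgroup of $U_J$.*

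*Proof.* Take any $v\in U_J$ and a $k_0(v)$-generic $p\in U_J$. Put $q=f_{-d^2}(p)$ and $\rho=qp^{-1}$. Identity (2) with $b=b'=\varepsilon d$ can be rewritten as
$$\delta_{qv}\,\delta_v\,\delta_{pv}^{-1}\,\delta_{\rho^{-1}v}^{-1}\colon\ (u,\varepsilon)\mapsto(\rho\,u\,v^{-1}\rho v,\ \varepsilon).\tag{4}$$
The right-hand side does not change when $v$ is replaced by $p^2v$. Equate the two resulting left-hand sides. By (1), all the centres that occur, except possibly $v$, are generic. Hence $\delta_v\in\Delta$ for every $v\in U_J$.

It follows that $\Delta$ is normalised by conjugation by $U_J$, so $\Gamma_1$ is normal. It also follows that $\Delta$ is normalised by the inversion $u\mapsto u^{-1}$, which transforms $\delta_v$ into $\delta_{v^{-1}}$.

Now let $(v,p)$ be generic. Comparing (4) for the centres $v$ and $1$, we see that $\Delta$ contains right multiplication by the non-central element $\gamma=v^{-1}\rho v\rho^{-1}$. By inversion, it contains left multiplication by $\gamma^{-1}$. So $\gamma\in\Gamma_1$. ∎

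## 5. Finite generation

Fix a finitely generated subgroup $H\subseteq\Gamma_1$ such that its image in $G$ and the group $\varphi(H)$ are both dense. We write $h\cdot X=hXh^{-1}$.

Choose a finite symmetric generating set of $H$. For each generator $\gamma$, express conjugation by $\gamma^{-1}$ as a product of transformations $\delta_v^{\pm1}$ with generic centres. Let $L\supseteq k_0$ be a countable field over which $H$ and these centres are defined.

Take an $L$-generic pair $(p_1,p_2)$ in $U_J$ and put
$$L_1=L(p_1,p_2),\qquad \beta=(1-\lambda_a)(\beta(p_1)-\beta(p_2)),\qquad M=\mathbb Z[H]\cdot\beta\subseteq\mathfrak u.$$
Let $\Theta\subseteq H$ be an infinite set whose elements have distinct images in $G$. Put
$$\Omega=\Theta\times M,\qquad x(t,X)={\rm cay}(X).$$
This is defined because $X$ specialises to $0$ when $p_1=p_2$.

Let $S_0$ be the group of maps $\Omega\to U_J$ that depend only on $t$. From now on, marks belong to $S_0\times\{\pm1\}$, and genericity of maps is understood pointwise.

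A *path* is a finite sequence of moves of the following types, starting at the point $x$:

* steps (S1) whose coefficients lie in $S_0$ and take values in $U(L_1)$;
* steps (S2) with $b=\pm a$;
* turns with centres in $U_J\cap U(L_1)$.

A path is *admissible* if the current point $y$ is generic before each step (S2), and $yv^{-1}$ is generic before each turn with centre $v$.

**Lemma 5.** *For each admissible path, there is a finite set $\mathcal C_0$ of $L_1$-generic marks with the following property. Let $\mathcal C\supseteq\mathcal C_0$ be a set of $L_1$-generic marks, and suppose that the path takes $(x,\mathcal C)$ to $(x',\mathcal C')$. Then $x'$ and $x'\langle\mathcal C'\rangle$ lie in the closure of $S_0\cup\{x\}\cup x\langle\mathcal C\rangle$.*

*Proof.* Let $S$ be this closure. We show by induction along the path that $S$ contains the current point $y$ and its values on the current marks. The marks remain $L_1$-generic, and $y$ takes values in $U(L_1)$.

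Steps (S1) cause no difficulty. So suppose that $y$ is generic and that the next move is a step (S2) or a triangle. By Lemma 3, it suffices to show that $f_a(y)$ and $f_{-a}(y)$ lie in $S$.

Fix an $L_1$-generic $v\in U_J$. Consider the four marks
$$(v,\varepsilon)\quad\text{and}\quad\delta_v^{-1}(1,\varepsilon)=(f_{-\varepsilon d}(v^{-1})v,\ \varepsilon),\qquad\varepsilon=\pm1.$$
They are $L_1$-generic by (1). Pull them back to the beginning of the path and include the resulting marks in $\mathcal C_0$. By induction, $S$ contains the values of $y$ on these four marks. In particular, it contains $f_{\pm a}(yv^{-1})$.

Now make an auxiliary turn with centre $v$. The pair $(yv^{-1},f_{-\varepsilon d}(v^{-1}))$ is generic, and so are its images along the triangle. Applying Lemma 3 three times to the mark $\delta_v^{-1}(1,\varepsilon)$, we obtain $y\langle1,\varepsilon\rangle=f_{\varepsilon a}(y)\in S$. ∎

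Let $\mathfrak L$ be the group of permutations of $\Omega$ generated by the maps that fix $t$ and send $X$ to
$$\gamma\cdot X,\qquad \gamma\cdot(X+\beta)-\beta,\qquad \gamma\cdot(X+t\cdot\beta)-t\cdot\beta,\tag{5}$$
where $\gamma$ runs through the generators of $H$.

**Proposition 3.** *There is a finite set $\Xi\ni x$ of maps $\Omega\to U_J$ whose closure is $\mathfrak L$-invariant.*

*Proof.* We realise each map (5) by an admissible path that fixes all marks.

Let $P_\gamma$ be conjugation by $\gamma$, followed by the chosen turns, which undo this conjugation on the marks. This realises the first map.

Let $T$ be the path $(m_{p_1}f_am_{p_1}^{-1})(m_{p_2}f_am_{p_2}^{-1})^{-1}$, written out in steps. By (3), it translates $X$ by $\beta$. Conjugating it by $t$ gives a path $T_t$ that translates $X$ by $t\cdot\beta$. Whatever $T$ and $T_t$ do to the marks, the reverse paths undo it. So $T^{-1}P_\gamma T$ and $T_t^{-1}P_\gamma T_t$ fix the marks and realise the other two maps.

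For admissibility, it suffices to consider $P_\gamma$ and $T$ started at ${\rm cay}(X)$ with $X\in M$. Every point visited is the value at $(p_1,p_2)$ of a rational map defined over $L$. It is generic if its specialisation at $p_1=p_2=p$ is defined and generic. Under this specialisation, the starting point becomes $1$.

For $P_\gamma$, the element $yv^{-1}$ becomes $v^{-1}$, which is generic. For $T$, the first three steps (S2) are applied to
$$r_1=f_{-a}(p),\qquad r_2=f_{-a}(r_1)\,p^{-1},\qquad r_3=f_{-a}(r_2)\,p,$$
and the last three steps retrace them. The functions $r_1$ and $r_2$ have degrees 1 and 2, so $r_3$ is non-constant as well. Now (1) applies.

Let $\mathcal C$ be the union of the sets $\mathcal C_0$ for these finitely many paths, and put $\Xi_1=\{x\}\cup x\langle\mathcal C\rangle$. By Lemma 5, the pullbacks of $\Xi_1$ under the maps (5) lie in the closure of $\Xi_1\cup S_0$. They therefore lie in the closure of $\Xi=\Xi_1\cup\Xi_0$ for some finite $\Xi_0\subseteq S_0$. The set $\Xi_0$ is fixed by $\mathfrak L$, and the set of maps (5) is closed under inversion. ∎

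## 6. Curves and differentials

Put $\mathfrak g=[{\rm Lie}\,G,{\rm Lie}\,G]$. Since the characteristic is not 2, the following standard facts hold:

* $\mathfrak g$ is an absolutely irreducible $G$-module of codimension at most one in ${\rm Lie}\,G$;
* $G$ embeds in ${\rm GL}(\mathfrak g)$;
* all other composition factors of $\mathfrak u$ are trivial.

Let $\mathcal A_H$ be the subring of ${\rm End}_k\,\mathfrak g$ generated by $H$. We say that a finite-dimensional $K[H]$-module $W$ *dominates* $\varphi$ if the Zariski closure of $H$ in ${\rm GL}(W)\times G'$ projects injectively, on $K$-points, to ${\rm GL}(W)$.

**Proposition 4.** *Some irreducible module $W$, on which $\mathbb Z[H]$ acts through $\mathcal A_H$, dominates $\varphi$.*

*Proof.* Embed $G'$ in some ${\rm SL}_r$. Let $\mathcal O$ be the $K$-algebra generated by the matrix entries of the maps $\varphi\circ\xi$, where $\xi\in\Xi$. It is Noetherian. By Propositions 2 and 3, $\mathfrak L$ acts on $\Omega$ by regular automorphisms.

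**A base point.** The infinite Noetherian space $\Theta\times\{0\}$ has a non-isolated point $(t_0,0)$. Let $(\mathcal S,\mathfrak m)$ and $(\mathcal S_0,\mathfrak m_0)$ be the local rings of $\Omega$ and of $\Theta\times\{0\}$ at this point. They are Noetherian, and $\mathcal S_0$ is a quotient of $\mathcal S$.

Let $I_H$ be the augmentation ideal of $\mathbb Z[H]$. By (5), $\mathfrak L$ contains the translations by all the curves
$$t\mapsto\eta\cdot(t\cdot\beta-t_0\cdot\beta),\qquad\eta\in I_H.$$
They form an abelian group $\mathcal N_0$. The group $\mathcal N_0\rtimes H$ fixes $(t_0,0)$ and so acts on $\mathcal S$.

The finitely many eigencharacters of $\mathcal N_0$ on $\mathfrak m/\mathfrak m^2$ are permuted by $H$. So they are fixed by a normal subgroup $H'$ of finite index. The $H$-invariant group $\mathcal N=I_{H'}\mathcal N_0$ then acts unipotently on every quotient $\mathcal S/\mathfrak m^j$.

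**A non-zero Taylor coefficient.** For $n\in\mathcal N$, let $\Phi(n)\in G'(\mathcal S_0)$ be the germ of $t\mapsto\varphi({\rm cay}(n(t)))$. It is the restriction of $n^*(\varphi\circ x)$, and it is congruent to $1$ modulo $\mathfrak m_0$.

We claim that some $\Phi(n)$ is not $1$. Suppose that $X\in\mathfrak u$ and that $I_{H'}I_H\cdot X$ is central. By density, $U$ acts unipotently on the module generated by $X$. As $U$ is reductive, $X$ is central. Hence there are finitely many $\eta_i\in I_{H'}I_H$ such that, for each non-central $X$, some $\eta_i\cdot X$ is non-central.

For $t\ne t_0$, the vector $t\cdot\beta-t_0\cdot\beta$ is non-central, because $\beta$ is $L$-generic. Since $\varphi$ is injective and $t_0$ is not isolated, the germs corresponding to the $\eta_i$ cannot all be trivial. This proves the claim.

By Krull's intersection theorem, there is a largest $j$ such that all the $\Phi(n)$ are congruent to $1$ modulo $\mathfrak m_0^j$. Modulo $\mathfrak m_0^{j+1}$, the map $\Phi$ takes values in ${\rm Lie}\,G'\otimes\mathfrak m_0^j/\mathfrak m_0^{j+1}$. A suitable linear functional on the second factor gives a non-zero $H$-equivariant map
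$$P\colon\mathcal N\to{\rm Lie}\,G'.$$

**The module $W$.** Let $\mathcal I\subseteq{\rm End}_K(\mathcal S/\mathfrak m^{j+1})$ be the span of the operators $n^*-1$, where $n\in\mathcal N$. This is a nilpotent algebra on which $H$ acts by automorphisms. By construction, $n^*-1\mapsto P(n)$ extends to a linear $H$-equivariant map $\mathcal I\to{\rm Lie}\,G'$. Its image $V$ is a non-zero $G'$-submodule. Since $G'$ is adjoint, it acts non-trivially on $V$.

Let $W_1,\dots,W_s$ be the composition factors of $\mathcal I/\mathcal I^2$. Let $\mathbf H$ be the closure of $H$ in ${\rm GL}(\mathcal I)\times G'$, and let $\mathbf N_i$ be the kernel of $\mathbf H(K)$ on $W_i$. The group $\bigcap\mathbf N_i$ acts unipotently on $\mathcal I$, hence on $V$. So it does not map onto $G'(K)$.

If every $\mathbf N_i$ mapped onto the perfect group $G'(K)$, then so would their iterated commutator, which lies in $\bigcap\mathbf N_i$. Therefore some $\mathbf N_i$ has trivial image in the simple group $G'(K)$. Then $W=W_i$ dominates $\varphi$.

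Finally, $n\mapsto n^*-1$ is additive modulo $\mathcal I^2$. Hence $W$ is killed by the annihilator of $\mathfrak u$ in $\mathbb Z[H]$. This annihilator contains a product of the annihilators of the composition factors of $\mathfrak u$. The annihilator of $W$ is a prime ideal and $W$ is non-trivial, so $W$ is killed by the annihilator of $\mathfrak g$. ∎

## 7. Traces

All traces below are taken on $\mathfrak g$, or on the analogous module $\mathfrak g'$ of $G'$. The first lemma holds for any classical group over the fraction field of any suitable ring.

**Lemma 6.** *Let $\Lambda\subseteq G(k)$ be a dense subgroup such that, for each $\gamma\in\Lambda$, the commutator $[{\rm cay}(X),\gamma]$ lies in $\Lambda$ for all $X$ near $0$. Then the traces of the elements of $\Lambda$ generate the field $k$. This applies to big subgroups and to the image of $\Gamma_1$.*

*Proof.* Let $k_1$ be the field generated by the traces. For $\gamma_0,\gamma_1\in\Lambda$, put
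$$F(X)={\rm tr}\big(\gamma_1\,{\rm cay}(X)\,\gamma_0\,{\rm cay}(X)^{-1}\big).$$
Near $0$, this function takes values in $k_1$. Its differential at $0$ is $X\mapsto2\,{\rm tr}(\gamma_1[{\rm ad}\,X,\gamma_0])$. Since $\Lambda$ spans ${\rm End}\,\mathfrak g$, we can choose $\gamma_0$ and $\gamma_1$ so that the differential is non-zero.

The differences $F(X)-F(0)$ show that each neighbourhood of $0$ contains infinitely many elements of $k_1$. So, for any $X\in\mathfrak u$, the rational function $b\mapsto F(bX)$ takes values in $k_1$ at infinitely many points of $k_1$. It is therefore defined over $k_1$, and its derivative $dF_0(X)$ lies in $k_1$. A non-zero $k$-linear form is onto $k$, so $k_1=k$.

For big subgroups, the hypothesis holds because the commutator map of $G$ lifts to a morphism into $\widetilde G$. For $\Gamma_1$, it holds by normality. ∎

Let $\mathcal A\subseteq{\rm End}_k\,\mathfrak g$ be the ring generated by $\Gamma_1$, and let $O\subseteq k$ be its centre. This ring is prime and satisfies a polynomial identity. By Posner's theorem [Row80], the central localisation ${\rm Frac}(O)\mathcal A$ is a finite-dimensional central simple algebra over ${\rm Frac}(O)$. So the traces lie in ${\rm Frac}(O)$. By Lemma 6, ${\rm Frac}(O)=k$. Consequently, every element of ${\rm End}_k\,\mathfrak g$ is carried into $\mathcal A$ by a non-zero element of $O$.

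**Lemma 7.** *For each non-zero $\pi\in O$, some non-central $\gamma\in\Gamma_1$ satisfies $\gamma-1\in\pi\mathcal A$.*

*Proof.* Choose $X\in\mathfrak u$ and $\gamma_0\in\Gamma_1$ such that the curve $\gamma(s)=[{\rm cay}(sX),\gamma_0]$ is non-constant in $G$. After rescaling $X$, it acts on $\mathfrak g$ as $1+s\,g(s)/q(s)$ with $g\in\mathcal A[s]$ and $q\in1+sO[s]$. For $s\in\pi O$ at which the curve is defined,
$$\gamma(s)-1=s\,g(s)-(q(s)-1)(\gamma(s)-1).$$
The right-hand side lies in $\pi\mathcal A$ as soon as $\gamma(s)\in\Gamma_1$, which holds for small $s$.

It remains to find infinitely many small $s\in\pi O$. The group $U_J$ preserves an $R$-order, so $eO\subseteq R$ for some non-zero $e\in R$. Given a level $J'$, write a non-zero element of $eJ'$ as $o_1/o_2$ with $o_i\in O$. Then the infinite set $\pi o_1O$ lies in $J'$. ∎

**Proposition 5.** *The group $G'$ has the same type as $G$. There is an embedding $\sigma\colon k\to K$ with $\sigma({\rm tr}\,\gamma)={\rm tr}\,\varphi(\gamma)$ for all $\gamma\in\Gamma_1$.*

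*Proof.* Some element of $\Gamma_1$ has transcendental trace, and so has infinite order in $G$. Together with Lemma 1, this shows that every sufficiently large finitely generated subgroup of $\Gamma_1$ is dense in $G$ and has dense image in $G'$. Fix such a subgroup $H_0$, and a non-zero element $\tau$ of the ring generated by its traces.

Since ${\rm Frac}(O)=k$, we can choose a finitely generated subring $O_0\subseteq O$ and a non-zero $\pi\in O_0$ such that $B=O_0[1/\pi]$ has these properties:

* $2$ and $\tau$ are units of $B$;
* $G$ and $\mathfrak g$ extend to an adjoint group scheme over $B$ and a free module $\mathfrak g_B$, whose fibres are the corresponding modules of the fibres of $G$;
* $H_0$ maps into $G(B)$ and spans ${\rm End}_B\,\mathfrak g_B$.

Take $\gamma$ as in Lemma 7. Choose a finitely generated subgroup $H\subseteq\Gamma_1$ containing $H_0$ and $\gamma$, so large that $O_0\subseteq\mathcal A_H$ and $\gamma-1\in\pi\mathcal A_H$. Let $W$ be given by Proposition 4.

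By Schur's lemma, $O_0$ acts on $W$ through a homomorphism $\chi\colon O_0\to K$. If $\chi(\pi)=0$, then $\gamma$ acts trivially on $W$, and so $\varphi(\gamma)=1$. This contradicts Lemma 1. Hence $\chi$ extends to $B$, and ${\rm End}_B\,\mathfrak g_B$ acts on $W$. As an $H_0$-module, $W$ is therefore a multiple of the fibre $\mathfrak g_\chi$.

It follows that the closure $\mathbf H_0$ of $H_0$ in $G_\chi\times G'$ projects injectively to $G_\chi$. Its image has dimension at least $\dim G'\ge3$ and acts irreducibly on $\mathfrak g_\chi$. So the Lie algebra of the image meets $\mathfrak g_\chi$, and hence contains it. The image thus has codimension at most one. Codimension one could occur only in type $A_l$ with $l\ge2$, where there are no such subgroups. So the image is $G_\chi$.

Since $G_\chi(K)$ is simple, both projections of $\mathbf H_0$ are bijective isogenies. For classical types in characteristic $\ne2$, every isogeny is a central isogeny composed with a power of the Frobenius map [BTi73, §3]. Therefore $G'$ has the same type as $G$, and
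$${\rm tr}\,\varphi(h)=\chi({\rm tr}\,h)^{\ell}\qquad\text{for all }h\in H_0,$$
where $\ell$ is an integer power of the characteristic exponent of $K$.

So ${\rm tr}\,h\mapsto{\rm tr}\,\varphi(h)$ extends to a homomorphism on the trace ring of $H_0$. This homomorphism does not depend on our choices, and it does not kill $\tau$. As $\tau$ was arbitrary, it is injective. Let $H_0$ grow and apply Lemma 6. ∎

## 8. Proof of the main theorems

**The homomorphism theorem.** Clearly (b) implies (a). Assume (a), and suppose first that $R$ is uncountable.

By Proposition 5, the irreducible representations $\mathfrak g\otimes_\sigma K$ and $\mathfrak g'$ of $\Gamma_1$ have equal characters. So they are isomorphic. Passing to Zariski closures, we obtain an isomorphism $\theta\colon{}^\sigma G\to G'$ such that $\varphi=\theta\sigma$ on $\Gamma_1$.

Suppose that $\varphi$ and $\theta\sigma$ agree on a dense subgroup and on its conjugate by $\gamma$. Then $\varphi(\gamma)^{-1}\theta(\sigma\gamma)$ centralises a dense subgroup of $G'$, so it is trivial. Applied to the normal subgroup $\Gamma_1$, this gives agreement on $U_J$. For any $\gamma\in\Gamma$, the group $U_J\cap\gamma^{-1}U_J\gamma$ is dense, and so we get agreement on $\Gamma$.

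If $R$ is countable, pass to a non-principal ultrapower of all the data. The hypotheses are preserved, and $R$ becomes uncountable. The resulting field embedding sends ${\rm tr}\,\gamma$ to ${\rm tr}\,\varphi(\gamma)\in K$ for all $\gamma\in\Gamma$. By Lemma 6, it maps $k$ into $K$. Comparing characters as above completes the proof. ∎

**The isomorphism theorem** requires a verification of condition (a).

**Lemma 8.** *Let $\varphi$ be an isomorphism from $\Gamma$ onto a big subgroup $\Gamma'\subseteq G'(k')$. There is an integer $m\geq1$ such that $\varphi(\gamma)$ is strongly regular whenever $\gamma^m$ is.*

*Proof.* Let $n$ be the order of the fundamental group of $G'$. In positive characteristic, let $m_0$ be a power of ${\rm char}\,k'$ that kills all unipotent elements of $G'$. In characteristic zero, put $m_0=1$. Take $m=m_0n$, and suppose that $\gamma^m$ is strongly regular, with centraliser $T$.

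We first show that $s=\varphi(\gamma)^{m_0}$ is semisimple. This is clear in positive characteristic. In characteristic zero, suppose that $s$ has a non-trivial unipotent part. The one-parameter subgroup through it centralises $s$. By the Jacobson–Morozov theorem, it is the image of a root subgroup under a $k'$-homomorphism ${\rm SL}_2\to\widetilde G'\to G'$.

Conjugation by a diagonal element of infinite order close to $1$ now gives infinitely many $\Gamma'$-conjugate elements of $\Gamma'$ commuting with $s$. Their preimages lie in $T$. This is impossible, because a conjugacy class meets $T$ in a finite set.

Next, the connected centraliser of $s^n$ in $\widetilde G'$ is a reductive $k'$-group. It is unirational [Bor91, 18.2], so its points in any congruence subgroup are dense. The centraliser of $s^n$ in $\Gamma'$ is abelian. Hence this reductive group is a torus.

If an element of the Weyl group fixes $s$, then it fixes $\tilde s^{\,n}$, where $\tilde s$ is a lift of $s$ to $\widetilde G'(\overline{k'})$. Centralisers of semisimple elements in $\widetilde G'$ are connected [Ste68], so this Weyl element is trivial. Thus $s$ is strongly regular. The element $\varphi(\gamma)$ lies in the centraliser of its power $s$, so it is strongly regular too. ∎

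Apply the homomorphism theorem with $K=\overline{k'}$. We obtain $\varphi=\theta\sigma$, and $\sigma({\rm tr}\,\gamma)={\rm tr}\,\varphi(\gamma)$ for $\gamma\in\Gamma$. Lemma 6 for $\Gamma$ gives $\sigma(k)\subseteq k'$.

The isomorphism $\theta$ maps a dense set of $k'$-points to $k'$-points, so it is defined over $k'$. In particular, $G'$ is classical. Lemma 6 for $\Gamma'$ now gives $\sigma(k)=k'$. Finally, the traces determine $\sigma$, and density determines $\theta$. ∎

## 9. Automorphisms of classical groups

In this section $R=k$.

**Theorem 1.** *Let $(A,*)$ and $(A',*')$ be algebras with involution over infinite fields $k$ and $k'$ of characteristic $\ne2$. Suppose that they have the same type and the same degree $n\ge3$, with $n\ne4,8$ in the orthogonal case. Then every abstract isomorphism $U(k)\to U'(k')$ has the form $x\mapsto\zeta(x)\psi(x)$, where $\psi$ is an isomorphism of rings with involution and $\zeta$ is a homomorphism to the centre of $U'(k')$.*

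*Proof.* The isomorphism maps centre onto centre, so it induces an isomorphism of full subgroups of the adjoint groups. By the isomorphism theorem, the latter is $\theta\sigma$. For these types and degrees, $\theta$ comes from an isomorphism of algebras with involution [KMRT98, §26]. This gives $\psi$, and the remaining factor is central. ∎

**Theorem 2.** *Let $G$ be a classical $k$-group.*

(i) *If ${\rm char}\,k=0$, then ${\rm Aut}\,G(k)$ is naturally isomorphic to the automorphism group of the Lie ring ${\rm Lie}\,G$.*

(ii) *If $G'$ is an adjoint absolutely simple $k'$-group and $G'(k')$ is elementarily equivalent to $G(k)$, then $G'$ has the same type as $G$, and $k'$ is elementarily equivalent to $k$.*

*Proof.* (i) The centroid of ${\rm Lie}\,G$ is $k$, so every automorphism of this Lie ring is semilinear. Linear isomorphisms of simple Lie algebras in characteristic zero correspond bijectively to isomorphisms of their adjoint groups. Hence both automorphism groups consist of the pairs $(\sigma,\theta)$.

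(ii) By the Keisler–Shelah theorem, the two groups have isomorphic ultrapowers. Apply the isomorphism theorem over the corresponding ultrapowers of the fields. ∎

Part (i) says that all automorphisms of $G(k)$ are standard in the sense used in [Kly07].
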